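# Optimal Open Addressing Without Hash Functions

Claude

*Autonomous unpublished manuscript*

## Abstract

Bender, Kuszmaul, and Zhou showed that a dynamic set of $n$ keys can be kept in exactly $n$ array slots with constant-time operations. Their table relies on hash functions stored outside the array, and an update may be slow with probability $1/\mathrm{poly}(n)$.

For polynomial-size universes, we remove the hash functions and make the failure probability exponentially small. We construct a table whose entire state is the order of its $n$ keys, and that:

- answers queries deterministically in $O(1)$ worst-case time;
- performs each insertion and deletion in $O(1)$ time with probability $1-2^{-n^{1-\varepsilon}}$, for any constant $\varepsilon>0$;
- grows and shrinks one slot at a time, and never uses more than $O(1)$ words of scratch space.

By a recent lower bound, $\varepsilon$ cannot be replaced by $o(1)$. For universes of size up to $2^{\mathrm{poly}(n)}$, we obtain $O(1)$ probes per operation with high probability, still without hash functions. This is the whole range in which even a static solution is known.

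## 1 Introduction

Yao [Yao81] asked how quickly one can search an array that holds $n$ keys from a universe of size $U$, and nothing else. He proved that binary search is optimal when $U$ is enormous compared with $n$. Fiat and Naor [FN93] showed that smaller universes allow $O(1)$ probes, by an explicit scheme when $U\le\mathrm{poly}(n)$ and a non-explicit one when $U\le 2^{\mathrm{poly}(n)}$. Their tables are static.

The strongest dynamic result is *partner hashing*, due to Bender, Kuszmaul, and Zhou [BKZ25, Theorem 5.1]. It keeps $n$ keys in $n$ slots as $n$ changes. Queries take $O(1)$ worst-case time, and updates take $O(1)$ time with probability $1-1/\mathrm{poly}(n)$. It needs a constant number of $O(1)$-wise independent hash functions, whose descriptions live outside the array.

This leaves two gaps. Static tables need no outside information, so must dynamic ones? And dictionaries with unrestricted memory can achieve failure probability $2^{-n^{1-\varepsilon}}$ on polynomial universes [Kus22], so must a full array be less reliable?

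**A table with no seed.** The answer to both questions is no. For $U\le \mathrm{poly}(n)$, Theorem 5.1 gives an explicit word-RAM table with these guarantees.

- **No external state.** An operation receives its argument, the number $n$, and an array holding a permutation of the $n$ keys.
- **Constant time, with exponentially small failure probability.** Queries take $O(1)$ worst-case time. Updates take $O(1)$ time with probability $1-2^{-n^{1-\varepsilon}}$. Answers are always correct.
- **Constant scratch space.** Every operation uses $O(1)$ temporary words, even when it rebuilds the table.

Updates still toss coins. A lower bound of Yingchareonthawornchai and Zuzic [YZ26] implies that they must, and that failure probability $2^{-n^{1-o(1)}}$ is unattainable in constant time (Remark 5.3).

For larger universes we prove two further results, both with polynomially small failure probability. For every $U$, a single universal hash function suffices for polynomially many updates, and two periodically refreshed ones suffice for any number (Theorem 6.1). For $U\le 2^{\mathrm{poly}(n)}$, no hash function is needed if one counts probes, as Yao did (Theorem 6.2). The latter result makes the Fiat–Naor theorem dynamic over its entire range.

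The main technical step is a new way to simulate memory in a permutation. Partner hashing cannot keep its hash functions in the memory that it simulates, because it needs them to read that memory. It also needs randomness to write. We encode $\Theta(n\log n)$ bits so that reading is a fixed arithmetic formula and writing is deterministic. Both take worst-case constant time, even while the keys that carry the encoding are being deleted.

### 1.1 Other related work

In *oblivious* open addressing, queries follow a fixed probe sequence. Tight dynamic bounds for that model appear in [BKZ24], and the insert-only case is settled in [FKK26]. Both works assume random hash functions. Comparison-based implicit dictionaries need no seed but take logarithmic time [FG06]. He [He26] recently sharpened Yao's impossibility bounds. Whether static $O(1)$-probe search extends beyond $U=2^{\mathrm{poly}(n)}$ remains open.

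We use several earlier ideas. From [BKZ25] we take the distinction between logical and physical layouts, the swaps that relate them, and the device of storing the key-locating structure in the simulated memory. We also follow that paper in letting some array segments hold the metadata of others.

Our decoder is a *rainbow* in the sense of [FN93], where rainbows for polynomial universes were first constructed. We give a version that needs no stored prime, using a ratio-set argument from sum-product theory [BKT04, GK07]. Our allocator is modeled on incremental copying garbage collection [Bak78]. Storing a bit in the order of two keys is a classical technique [Mun86].

The two auxiliary structures of Section 2 are adaptations. The first is Kuszmaul's amplified rotated trie [Kus22]. The second uses bucketing as in monotone perfect hashing [BBPV09].

## 2 Preliminaries

**The model.** Write $[a]=\{0,\dots,a-1\}$, and take logarithms to base 2. Keys lie in $[U]$, where $U=2^w$. We use a RAM with $w$-bit words. Arithmetic (including integer division), shifts, Boolean operations, finding the most significant bit, and drawing a random word each take unit time.

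A table with $n$ keys is an array $A[0..n-1]$ containing each key once. It is *seedless* if nothing except $A$ and $n$ survives between operations. The temporary words of an operation are its *registers*. An *update* is an insertion or deletion. The sequence of operations is fixed in advance and may have any length.

**Conventions.** A *memory* is a bit string in which $O(\log n)$ consecutive bits can be accessed in constant time. Our randomized components never err or overrun their time bounds, but they may *report failure*.

**Standard tools.** Besides Chernoff bounds, we use the following results.

- *Multiply-shift* [DHKP97]. For a random odd $\alpha\in[2^w]$ and $x\ne y$, the top $\ell$ bits of $\alpha x\bmod 2^w$ and $\alpha y\bmod 2^w$ agree with probability at most $2^{1-\ell}$.
- *Perfect hashing* [FKS84], implemented with this family. One can store $B$ keys with values, all of $O(\log B)$ bits, in $O(B\log B)$ bits. Lookups take $O(1)$ worst-case time, and construction takes $O(B)$ expected time.
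- *Fusion trees* [PT14]. A set of $O(\log s)$ records of $O(\log s)$ bits can be maintained deterministically in linear space, with $O(1)$-time insertions and searches.
- *McDiarmid's inequality* [McD89]. If $Z$ depends on $N$ independent variables, each of which can change it by at most $F$, then $\Pr[Z>\mathbb E Z+\lambda]\le e^{-2\lambda^2/(NF^2)}$.

**Indexes.** We need a dictionary in ordinary memory, which we call an *index*. Its coins will affect the order of the array, and hence its own future inputs. We therefore prove a guarantee that tolerates such feedback.

**Lemma 2.1.** *Fix $c\ge1$ and $\varepsilon\in(0,1)$. There is a constant $C_0$ such that the following holds for every constant $C\ge 1$ and all large $s$. An index of $C_0s\log s$ bits, initialized in $O(s)$ time, can map up to $s$ distinct keys to values, all of at most $c\log s$ bits. It supports $\mathrm{Get}(x)$ and $\mathrm{Put}(x,v)$ in $O(1)$ worst-case time. Get is deterministic and read-only. Put overwrites any earlier value and may report failure.*

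*For every fixed set $X$ of at most $Cs$ keys, the probability that failure is reported while only keys of $X$ have been put is at most $2^{-s^{1-\varepsilon}}$. This holds even if the calls depend on the state of the index.*

*Proof.* Let $F=2^{\lfloor(\varepsilon/5)\log s\rfloor}$, and view keys as strings of $D=O(1)$ characters from $[F]$. Create $b=\lceil s/\log s\rceil$ bins, each a fusion tree holding at most $k=\lceil 6DC\log s\rceil$ records. The bins allocate space from a common pool.

Every proper prefix $u$ of a stored key receives a random offset $r_u\in[b]$ when it first occurs. The offset of the empty prefix is kept in a fixed place. Every nonempty prefix $ua$ has a record holding its offset or, for a whole key, its value. This record goes to bin $(r_u+a)\bmod b$.

If that bin is full, the record goes to an ordinary $F$-ary trie, at a cost of $O(F\log s)$ bits. We report failure if this trie would exceed $s/F$ records. An operation follows $D$ prefixes and checks two places for each. The space is $O(s\log s)$ bits, with a constant independent of $C$.

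For the analysis, draw the offsets of all prefixes of keys in $X$ in advance. Let $Y_j$ count the nonempty prefixes of these keys that map to bin $j$. Whichever keys of $X$ are put, and in whatever order, at most
$$Z=\sum_j\max(0,Y_j-k)$$
records overflow. Since $F\le b$, each $Y_j$ is a sum of independent indicators, one per offset, with mean at most $DC\log s$. Hence $\Pr[Y_j\ge k]\le2^{-k}\le s^{-6}$, and $\mathbb EZ\le1$. There are $O(s)$ offsets, and each changes $Z$ by at most $F$. McDiarmid's inequality gives
$$\Pr[Z>s/F]\le e^{-\Omega(s/F^4)}\le2^{-s^{1-\varepsilon}}.\qquad\blacksquare$$

**Rank structures.** An index is too large to locate every key. Most keys will be located by the following static structure.

**Lemma 2.2.** *Fix $c\ge1$ and $\varepsilon,\gamma\in(0,1)$, and let $m$ be large. For any $m$ distinct integers of $c\log m$ bits, one can build a structure of $\gamma m\log m$ bits that returns the rank of each of them in $O(1)$ worst-case time. On other inputs it returns some element of $[m]$. Construction takes $O(m)$ time and $O(m\log m)$ bits, and reports failure with probability at most $2^{-m^{1-\varepsilon}}$.*

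*Proof.* Radix-sort the integers and cut them into buckets of $B=\Theta(m^\delta)$ consecutive elements, for a small constant $\delta\le\varepsilon/2$. Build a constant-depth trie of fan-out $\Theta(\sqrt B)$ on the bucket minima. Label each leaf and each missing child with the bucket of the inputs that arrive there. This takes $O((m/\sqrt B)\log m)$ bits and finds an input's bucket in constant time.

In each bucket, find an injective multiply-shift map to $O(\log B)$ bits. Use perfect hashing to map the resulting signatures to ranks within the bucket. The total space is $O(\delta m\log m)+o(m)$ bits, where the first constant is absolute. This is at most $\gamma m\log m$ for small $\delta$.

By Markov's inequality, an attempt at one bucket, cut off after $O(B)$ steps, succeeds with probability at least $1/2$. Allow $4\lceil m/B\rceil$ attempts in total. They fail to finish all buckets with probability $e^{-\Omega(m/B)}$. ∎

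## 3 A Warmup: Reading Without a Seed

We first show that a constant number of keys can spell out $\Theta(\log m)$ bits under a fixed decoding rule.

**Proposition 3.1.** *For every integer $c\ge1$ there are constants $t,d$ with the following property. Let $m$ be a large power of two, and set*
$$q=2^{\lfloor(\log m)/(2d)\rfloor},\qquad Q=2^{\lceil c(\log m)/d\rceil},\qquad R=(m/2)^{1/d}.$$
*Then $q^t\le m^{1/4}$ and $Q\le2m^{1/4}$. Moreover:*

*(a) There is a function $\varphi:[Q]^t\to[q]$, computable in $O(1)$ time given $m$, such that $\varphi(\Sigma^t)=[q]$ for every $\Sigma\subseteq[Q]$ with $|\Sigma|\ge q$.*

*(b) Take any $m$ distinct keys of $c\log m$ bits, written as $d$ digits in base $Q$. Call a digit value* light *at a position if at most $m/R$ keys have it there, and* heavy *otherwise. At some position, at least $m/(2d)$ keys have a light digit.*

*Proof.* Choose $k$ with $2^k>2c+k$, and let $t=4\cdot6^k$ and $d=2t$. The two size bounds follow, since $d\ge4c$.

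For (a), define
$$\rho(a_1,a_2,a_3,a_4)=\left\lfloor q\cdot\frac{a_1-a_2}{a_3-a_4}\right\rfloor$$
when this is defined and lies in $[q]$, and $\rho=0$ otherwise. Also define
$$\sigma(a_1,a_2,a_3,a_4,y,z)=qy+\bigl(\rho(a_1,a_2,a_3,a_4)+1\bigr)z.$$
Let $\Sigma_0=\Sigma$ and $\Sigma_{j+1}=\sigma(\Sigma_j^6)$. Then $\Sigma_j\subseteq[Q(2q)^j]$. Call $\Sigma_j$ *complete* if $\rho(\Sigma_j^4)=[q]$.

If $\Sigma_j$ is complete, so is $\Sigma_{j+1}$. Indeed, $\Sigma_{j+1}$ contains a translate of $q\Sigma_j$, and $\rho$ is unchanged by scaling and translating its arguments.

Suppose $\Sigma_j$ is not complete. Let $v$ be the least element of $[q]$ missing from $\rho(\Sigma_j^4)$. Since $0$ is attained, $v\ge1$, and $v-1$ is attained. Thus $\Sigma_{j+1}$ contains $qy+vz$ for all $y,z\in\Sigma_j$. These numbers are distinct: an equality $qy+vz=qy'+vz'$ with $z\ne z'$ would give $\rho(y,y',z',z)=v$. Hence $|\Sigma_{j+1}|\ge|\Sigma_j|^2$.

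If $\Sigma_k$ were not complete, no earlier set would be, and we would have
$$q^{2^k}\le|\Sigma_k|\le Q(2q)^k\le2(2q)^{2c+k}.$$
This is false for large $m$. So we let $\varphi$ apply $\rho$ to four depth-$k$ trees of $\sigma$'s. All intermediate values have $O(\log m)$ bits.

For (b), each position has fewer than $R$ heavy values. Fewer than $R^d=m/2$ keys can therefore consist entirely of heavy digits. Each remaining key has a light digit, and we average over the $d$ positions. ∎

## 4 A Fixed-Size Block with a Deterministic Memory

We now turn the decoder into a writable memory that survives the replacement of a constant fraction of its keys.

**Theorem 4.1.** *Fix an integer $c\ge1$ and $\varepsilon\in(0,1)$. There are constants $\kappa,\eta\in(0,1)$ and $C_1$ such that the following holds for every constant $C\ge1$ and all large powers of two $m$.*

*Any $m$ keys of $c\log m$ bits can be* sealed*, meaning arranged in a* block *of $m$ slots and assigned an $O(1)$-bit* tag*. Sealing takes $O(m)$ time and $C_1m\log m$ bits of ordinary memory. Given only $m$ and the tag, the block supports the following in $O(1)$ worst-case time with $O(1)$ registers:*

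- *$\mathrm{Find}(x)$, which returns the slot of $x$ or reports that it is absent;*
- *$\mathrm{Replace}(x,y)$, which removes a present key $x$ and adds an absent key $y$;*
- *Read and Write on a* user memory *of $\kappa m\log m$ bits, whose content Replace preserves.*

*Find and Read are deterministic and read-only. The block supports $m^2$ calls to Write and Replace, at most $\eta m$ of them to Replace.*

*Only sealing and Replace can report failure. For every set $X$ of at most $Cm$ keys fixed before sealing, the probability of a failure while the block has received only keys of $X$ is at most $2^{-m^{1-\varepsilon}}$. This holds even if the calls depend on the state of the block.*

We store a symbol by bringing together $t$ keys whose digits decode to it. There are two obstacles.

**Allocation itself requires writes.** Finding an unused key with a given digit requires a counter, and changing that counter requires more unused keys. We stop this recursion by giving a few memory cells a private key for every digit. These cells hold the counters for all the others.

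**Digits can run out.** Deletions or repeated writes may exhaust a digit. Since $\varphi$ is onto for *every* alphabet of $q$ digits, the writer can keep switching to a well-stocked alphabet. Earlier symbols remain readable, because the decoder does not depend on the alphabet.

### 4.1 Encoding the memory

**The logical layout.** The tag is the digit position from Proposition 3.1(b). Call the digit of $x$ at this position its *color* $\chi(x)$. Colors are classified as light or heavy once, at sealing. Let $x^*$ be the concatenation of a bit that is 1 for heavy colors, the color $\chi(x)$, and $x$.

The *logical layout* $L[0..m-1]$ initially lists the keys in increasing order of $x^*$. Its first $\lfloor m/(2d)\rfloor$ slots hold keys of light colors. Among these slots, color $a$ occupies a possibly empty interval, called its *shelf*, of length $\mathrm{len}_a\le m/R$. A shelf may later lose slots from its right end. The slots that remain on shelf $a$ always logically hold keys of color $a$.

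From the slots after the shelves we form *cells* of $t$ consecutive slots each. There are $M=\lfloor m/(32dt)\rfloor$ *main cells* and $S=O(Q)$ *control cells*.

**The physical layout.** The actual content of the block is $A[j]=L[\pi(j)]$, where $\pi$ is an involution that pairs some cell slots with shelf slots. A cell is *attached* if all its slots are paired, and *detached* if none are. Between operations every cell is attached. The *value* of the cell starting at slot $j$ is
$$\varphi\bigl(\chi(A[j]),\dots,\chi(A[j+t-1])\bigr)\in[q].$$
It can be read from $m$ and the tag alone. As $\log q=\Theta(\log m)$, a memory access touches $O(1)$ cells.

**What the cells store.** The control cells hold a *generation number* $g$, a *cursor* in $[M]$, and a counter $\mathrm{cnt}_a$ for each color. Each counter is stamped with the generation in which it last changed, and is read as zero in later generations.

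The main cells hold at least $4\kappa m\log m$ bits, for a constant $\kappa>0$. They store:

1. each color's heavy bit, shelf start, and $\mathrm{len}_a$;
2. a *recipe table* $T$, which gives for each $v\in[q]$ a tuple of colors with $\varphi(T[v])=v$, and $O(q)$ cells for computing its successor;
3. the rank structure of Lemma 2.2 for the original strings $x^*$, with $\gamma=\kappa$;
4. an index of capacity $\lceil2\eta m\rceil$, giving the logical slots of keys that have arrived or logically moved since sealing;
5. the user memory.

Choose $\eta\le1/(16d)$ so that item 4 takes at most $\kappa m\log m$ bits. By Lemma 2.1, this choice is independent of $C$. Items 1 and 2 take $o(m)$ bits, so everything fits.

**Finding keys.** Let $\mathrm{loc}(x)$ be the index entry of $x$ if there is one, and the rank reported for $x^*$ otherwise. For a present key, this is its logical slot. Consequently $\pi(j)=\mathrm{loc}(A[j])$. As in partner hashing, Find$(x)$ computes $i=\mathrm{loc}(A[\mathrm{loc}(x)])$ and tests whether $A[i]=x$.

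### 4.2 Writes and replacements

During a Write or Replace, changes to cells first go to a *cache* in the registers. A cached value overrides the physical one, and every uncached cell is attached. The operation ends by calling Flush.

> **Detach(cell).** Cache the cell's value if it is not already cached. For each slot $j$ of the cell, swap $A[j]$ with $A[\mathrm{loc}(A[j])]$.
>
> **Store(cell).** Detach the cell, and let $(a_0,\dots,a_{t-1})=T[v]$, where $v$ is its value. For each $i\in[t]$, swap the key in slot $i$ of the cell with the key at the following offset on shelf $a_i$:
> - for control cell number $s\in[S]$, offset $st+i$;
> - for a main cell, offset $St+2\,\mathrm{cnt}_{a_i}+(g\bmod2)$, after which $\mathrm{cnt}_{a_i}$ is incremented.
>
> Remove the cell from the cache.
>
> **Flush.** While some main cell is cached, Store it, Store the main cell at the cursor, and advance the cursor cyclically. Increment $g$ whenever the cursor wraps around. Finally, Store every cached control cell.

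Storing a main cell adds only control cells to the cache. Storing a control cell adds nothing. Thus Flush empties a cache of constant size in constant time. It changes the value of no main cell, so loc remains correct while it runs.

A Write puts the new values in the cache. A replacement proceeds as follows.

> **Replace$(x,y)$.** Let $j=\mathrm{loc}(x)$.
> - If $j$ is on no shelf, Detach the cell containing $j$, if any. Set $A[j]=y$ and Put$(y,j)$.
> - If $j$ is on shelf $a$, let $j'$ be the last slot of that shelf. Detach the cells paired with $j$ and $j'$, if any. Let $z=A[j']$. Set $A[j]=z$ and then $A[j']=y$. Put$(y,j')$ and, if $j\ne j'$, Put$(z,j)$. Decrement $\mathrm{len}_a$.

All detaching here precedes the change to $L$, and Flush follows the completed Puts. So loc is never evaluated in an inconsistent state. The slots $j$ and $j'$ are unpaired when they change, and $z$ has color $a$, so the shelf invariant is preserved.

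**Renewing the recipes.** Define
$$\mathrm{stock}(a)=\mathrm{len}_a-St-2\,\mathrm{cnt}_a,\qquad \theta=\frac{m}{8dQ}=\Omega(m^{3/4}).$$

**Claim 4.2.** *At every moment, at least $q$ colors have stock at least $\theta$.*

*Proof.* A generation contains at most $2M$ Stores of main cells, so $\sum_a\mathrm{cnt}_a\le2Mt\le m/(16d)$. Each Replace removes at most one shelf slot. Therefore
$$\sum_a\mathrm{stock}(a)\ge\left\lfloor\frac m{2d}\right\rfloor-\eta m-QSt-\frac m{8d}\ge\frac m{4d},$$
using $QSt=O(\sqrt m)$. Colors with stock below $\theta$ contribute at most $m/(8d)$ in total. Every other color contributes at most $m/R$. So there are at least $R/(8d)\ge q$ other colors. ∎

A background routine scans the colors and selects the first $q$ whose stock is at least $\theta/2$ when inspected. It evaluates $\varphi$ on all $q^t$ tuples of selected colors, fills a spare recipe table, makes that table current, and starts over. One run takes at most $P=\Theta(m^{1/4})$ steps. Every Write and Replace performs one step just before its Flush.

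Each operation lowers a stock by $O(1)$, and $P=o(\theta)$. Thus the colors that Claim 4.2 provides at the start of a run still qualify when inspected. The scan finds $q$ colors, and Proposition 3.1(a) shows that every recipe gets filled.

**Claim 4.3.** *Every slot chosen by Store lies on the intended shelf and is unpaired.*

*Proof.* Each color in the current recipe table had stock at least $\theta/2$ at most $O(P)$ Stores and replacements ago. (The sealing procedure below ensures this for the first table.) Its stock is therefore at least $\theta/2-O(P)\ge2$. This places both kinds of offset on the shelf.

An offset below $St$ belongs to one slot of one control cell, which has just been detached.

For the other offsets, note that every completed generation stores every main cell. So each attached main cell was last stored in generation $g$ or $g-1$. Those of generation $g-1$ use offsets of the other parity. Those of generation $g$ use smaller values of the counter. ∎

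It follows that Store attaches its cell with the correct value.

### 4.3 Putting the pieces together

*Proof of Theorem 4.1.* It remains to describe sealing. In ordinary memory, compute the tag, the logical layout, and items 1, 3, 4, and 5. This takes $O(m)$ time.

Attach the main cells one by one using the rule in Store, and regard this as generation 0. Keep the counters and recipe table in ordinary memory for now, and recompute the table once every $P$ cells. Each recomputation takes $O(P)$ time, for $O(m)$ in total. Claims 4.2 and 4.3 apply to this process as well.

Leave the $O(q)\le O(P)$ cells of item 2 for last. Compute one more recipe table and encode it in those cells, with the background routine at its start. Then set $g=1$ and the cursor to 0, and attach the control cells.

Only the rank construction and the index can fail. Applying Lemmas 2.1 and 2.2 with $\varepsilon/2$ gives the stated probability. ∎

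## 5 Dynamic Resizing

Blocks have a fixed size and a limited lifetime. Continually replacing them yields the main theorem.

**Theorem 5.1.** *For all constants $c\ge1$ and $\varepsilon\in(0,1)$, there is a seedless table that is always correct and uses $O(1)$ registers. Every operation that starts with $n$ keys, where $n$ is sufficiently large and $U\le n^c$, satisfies the following. A query is deterministic and takes $O(1)$ worst-case time. An update takes $O(1)$ time with probability at least $1-2^{-n^{1-\varepsilon}}$, and $O(1)$ time in expectation.*

Let $n_0$ be the larger of $2^{\lfloor w/c\rfloor}$ and a sufficiently large constant. While $n<n_0$, the array is unordered and is searched by scanning. The insertion that reaches $n_0$ calls the rebuild procedure described below. From now on, $n\ge n_0$. We use Lemma 2.1 and Theorem 4.1 with parameters $\lceil2c\rceil$ and $\varepsilon/2$.

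**High-level structure.** Updates are grouped into *epochs*. An epoch that starts with $n_1$ keys has as its *scale* the power of two $m$ with $Km\le n_1<2Km$, for a constant $K$ chosen below. The epoch will last at most $\eta m/8$ updates. Consecutive scales therefore differ by a factor of at most two.

The array has three kinds of slots.

- The first $h=O(1)$ slots form the *header*. Each consecutive pair encodes one bit by being in increasing or decreasing order.
- There are $O(K)$ sealed blocks, whose lengths are the current or previous scale.
- All other slots are *open*. The *current index* maps the keys in open slots to their positions.

Some blocks are *hosts*. Their user memories hold a *workspace* of four files: the current index, an index under construction, an area for sealing, and the saved state of a background job. Each file will need at most $C_2m\log m$ bits, where $C_2\ge \max(1,C_1)$ is independent of $K$.

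Every block offers at least $\kappa m(\log m)/4$ bits. We give each file $\lceil4C_2/\kappa\rceil$ hosts, let $H$ be the total number of hosts, and set $K=3H+1$.

The header records the scales, the sealed blocks, their tags, and the hosts. Since $\log m-\lfloor\log n\rfloor$ is bounded, and blocks start at $h$ plus a multiple of their length, $O(1)$ bits suffice. An operation starts by reading the header. An update ends by rewriting it.

**Key operations.** A query scans the header, calls Find on every block, and checks the slot suggested by the current index, if that slot exists. This takes $O(1)$ worst-case time. An update begins with a query.

An insertion appends its key. A deletion of $x$ removes the key $y$ in the last slot, which will always be open. If $y\ne x$, it then *replaces* $x$ by $y$. It does so by calling Replace if $x$ is in a block, and by overwriting $x$ otherwise.

Whenever a slot covered by an index receives a key, we Put the key's position. Stale entries are harmless, because queries check the array.

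**Background work.** The background job consists of three kinds of stages, interleaved with updates.

*Move* transfers the workspace to a disjoint set of hosts. It copies each file, while all workspace writes go to both copies. It then changes the hosts named in the header.

*Open* unseals a possibly empty set of non-host blocks. It initializes a new index of capacity $10m$, which covers these blocks and all open slots. It scans the covered slots and Puts their keys. Concurrent changes to these slots are also Put, including the $O(1)$ changes made by a Replace. Finally, it makes the new index current and removes the blocks from the header. No index covers a host, so workspace writes never trigger further Puts.

*Seal* turns an interval $I$ of $m$ open slots into a block. The interval will never contain the last slot, so updates affect it only through replacements. There are four steps.

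1. Copy the keys of $I$ to the workspace, mirroring replacements in the part already copied.
2. Seal the copy by Theorem 4.1, producing an *image* of the block. Meanwhile, queue the replacements that occur in $I$.
3. Apply queued replacements to the image until the queue is empty. From then on, apply each replacement to the image immediately.
4. For $j=0,\dots,m-1$, use the current index to swap the key at position $j$ of the image into position $j$ of $I$. If a replacement changes image positions already processed, redo those $O(1)$ positions at once.

In step 4, the interval and the image hold the same keys. A swap that corrects one position never disturbs a correct position. Thus $I$ ends up equal to the image, and we add it to the header.

**The schedule.** An epoch creates the blocks
$$I_i=[\,h+im,\ h+(i+1)m\,),\qquad 0\le i<J=\lfloor n_1/m\rfloor-1.$$
It begins with the blocks of the previous epoch, the first $H$ of which are the hosts. It then does the following.

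1. Move the workspace to the last $H$ old blocks.
2. For each $i$ in increasing order, Open the remaining old blocks that meet $I_i$, and Seal $I_i$. After sealing $I_{H-1}$, Move the workspace to $I_0,\dots,I_{H-1}$.
3. Open any remaining old blocks.

An epoch with $u$ updates needs $O(m+u)$ constant-time background steps. Performing a sufficiently large constant number of them per update finishes it within $\eta m/8$ updates.

**Claim 5.2.** *No host is opened, the last slot is always open, and no block, index, or file exceeds its capacity.*

*Proof.* There are at least $K-1=3H$ old blocks. The first $H$ new blocks meet only the first $2H$ old blocks, so they avoid the hosts.

A block of length $m$ lives through at most two epochs, and hence at most $3\eta m/8$ updates. It receives at most that many Replaces, counting those on its image, and $O(m)$ Writes. It lies within the first $h+n_1-m$ slots, while $n\ge n_1-3m/8$ throughout those epochs. So it never contains the last slot.

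Let $m'\le2m$ be the previous scale. At most $m+m'\le3m$ slots of the old blocks are open or being opened at any time. At most $2m'+m\le5m$ slots lie beyond the old blocks. An index thus starts by covering at most $8m$ keys. Further keys enter its slots only by insertion, and fewer than $m$ insertions occur in its lifetime. Capacity $10m$ suffices.

The indexes, copy, queue, and sealing area take $O(m\log m)$ bits. By Lemma 2.1 and Theorem 4.1, the constants are independent of $C$ and $K$. The job's remaining state takes $O(\log m)$ bits. This justifies the choice of $C_2$. ∎

**Rebuilding in place.** If a component reports failure, we finish the update on the set of keys, leaving them in any order, and rebuild. To do so with $O(1)$ registers, we use the inversion table of half the array as a slow memory.

Write the last $N=\lfloor n/2\rfloor$ slots as $B[0..N-1]$, and let
$$e_j=|\{i<j:B[i]<B[j]\}|\in\{0,\dots,j\}.$$
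Reading $e_j$ takes $O(n)$ time. Swapping $B[j]$ with its successor or predecessor in value among $B[0..j]$ changes $e_j$ by one. It changes no other $e_i$: the relative order of $B[0..j-1]$ is preserved, as is the set of keys before each later slot.

The numbers $e_j$ with $j\ge N/2$ therefore form a memory of at least $(n\log n)/5$ bits, with $O(n^2)$ access time. This is enough for sealing, since $m\le n/K$ and $K\ge5C_2$.

The first $H$ blocks lie in the first half of the array. Seal each one using the slow memory, and install its image by linear searches and swaps. These blocks now provide a workspace. Use it to seal the other blocks and index the open slots, then write the header. Restart if anything fails.

An attempt takes $O(n^3)$ time and succeeds with probability at least $1/2$. We regard a completed rebuild as an epoch with no updates.

**Putting the pieces together.** Fix an update that starts with $n$ keys. Its *window* consists of itself and the preceding $\lfloor n/4\rfloor$ updates. Let $X$ be the set of keys present at any time in the window. This set is fixed in advance, and $|X|\le2n$.

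Every block, image, or index in use during the update was created in the current or previous epoch, and hence within the window. Every structure created in the window has scale $m\ge n/(4K)$, so we may take $C=8K$.

Condition on the history before such a structure is created. Until the window ends, it receives only keys of $X$. By Lemma 2.1 and Theorem 4.1, it fails within the window with probability $2^{-\Omega(n^{1-\varepsilon/2})}$. The expected number of structures created in the window is $O(n)$, including rebuild attempts. So the update encounters a failure with probability at most
$$O(n)\cdot2^{-\Omega(n^{1-\varepsilon/2})}\le2^{-n^{1-\varepsilon}}.$$
Without a failure it takes $O(1)$ time. With one, it takes $O(n^3)$ expected time and restores all invariants before returning. This proves Theorem 5.1. ∎

**Remark 5.3 (The exponent cannot be $1-o(1)$).** For keys and cells of $2\lceil\log N\rceil$ bits, every deterministic membership structure with $N^{1+\gamma}$ cells needs $\Omega(\log\log(1/\gamma))$ amortized probes on some sequence of $O(N)$ insertions and queries [YZ26, Theorems 1.1 and 6.6]. We combine this with the coin-fixing argument of [Kus22].

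Suppose a table meets Theorem 5.1 for $c=3$ and a small $\varepsilon$, with time bound $\tau$. Preload it with $n=\lceil N^{1+2\varepsilon}\rceil$ dummy keys, marked by one extra bit. There are $2^{O(N\log N)}$ sequences to consider, and $N\log N=o(n^{1-\varepsilon})$. So one choice of coins makes all of them fast. Adding an operation counter gives a deterministic structure with at most $N^{1+3\varepsilon}$ cells. Hence $\tau=\Omega(\log\log(1/\varepsilon))$.

## 6 Larger Universes

We finish with two extensions that allow keys of more than $O(\log n)$ bits.

**Theorem 6.1.** *Fix a constant $a$. For every $U$, there is a table that keeps $n$ keys in $n$ slots, uses $O(1)$ registers, and answers queries in $O(1)$ worst-case time. Its only external state is one multiply-shift function, redrawn only after a failure. Its $i$-th update takes $O(1)$ time with probability $1-O(i/n^a)$. With two such functions, one of which is redrawn every $\Theta(n)$ updates, the probability is $1-O(1/n^a)$ for every $i$.*

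**Theorem 6.2.** *Fix integers $a,c\ge1$, and charge only for array accesses. There is a seedless table such that, whenever $\log U\le n^c$, a query makes $O(1)$ probes in the worst case, and an update makes $O(1)$ probes with probability $1-O(1/n^a)$.*

**Fingerprints.** Give each epoch a function $f$ from keys to $c'\log m$ bits, for a large integer constant $c'$. Run the construction of Section 5 with $c'$ in place of $\lceil2c\rceil$. The blocks, images, and indexes created in an epoch see a key $x$ only through $f(x)$. The array still holds the actual keys, and a query ends by comparing actual keys. An operation needs the functions of the current and previous epochs.

Two checks detect collisions, and each reports failure when triggered.

- Before Replace$(x,y)$ on a block or image, check whether it already contains the fingerprint of $y$.
- Before Putting slot $j$ in a workspace index, Get the existing entry $j_0$ for that fingerprint, if any. Check whether $j_0\ne j$, $j_0<n$, and $f(A[j_0])=f(A[j])$.

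The second check ensures that a valid entry is never overwritten by another key. Thus indexed slots have distinct fingerprints. An interval being sealed is covered by an index of the same epoch, so blocks start with distinct fingerprints. The first check keeps them distinct.

Every rebuild attempt draws a fresh $f$. The table is therefore always correct. The only new cause of failure is that a function in use is not injective on the set $X$ of the window.

*Proof of Theorem 6.1.* Take $n_0$ to be a constant. Let $f(x)$ be the top $\min(w,c'\log m)$ bits of $\alpha x\bmod2^w$. When all $w$ bits are kept, $f$ is injective. Only $O(1)$ scales can occur in the window. So for $c'\ge a+2$, a fresh $\alpha$ causes a collision on $X$ at one of them with probability $O(n^{-a})$.

The first $i$ updates draw $O(i)$ multipliers in expectation, which gives the first bound. If each epoch draws its own multiplier, only those drawn in the window matter. There are $O(n)$ of them in expectation, and $c'\ge a+3$ gives the second bound. ∎

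**Storing the fingerprint functions in the array.** For Theorem 6.2, let $n_0$ be the larger of $\lceil w^{1/c}\rceil$ and a constant, so that $w\le m^{2c}$. Let $f(x)=x\bmod p$, for a random prime $p<m^{c'}$ drawn anew in each epoch. A nonzero difference of keys has at most $w$ prime factors. Thus $f$ has a collision on $X$ with probability $O(n^2w(\log m)/m^{c'})$, which is $O(n^{-a-1})$ for large $c'$.

The two primes in use take $O(\log m)$ bits. We encode them using a random coloring, as Fiat and Naor do in the static case.

**Claim 6.3.** *Let $t'=2c+2$ and $q'=\lceil m^{1/4}\rceil$. There is a function $\psi_m:[U]^{t'}\to[q']$ with the following property. For every set $Y$ of at least $m$ keys, each value is taken by at least a $1/(2q')$ fraction of the $t'$-tuples of distinct keys of $Y$.*

*Proof.* By averaging over subsets, it suffices to consider $|Y|=m$. A random function fails for a given set and value with probability $e^{-\Omega(m^{t'}/q')}$. There are at most $q'2^{wm}$ such pairs, and $wm\le m^{2c+1}=o(m^{t'}/q')$. ∎

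Fix the lexicographically first such function. It depends only on $m$ and $w$.

*Proof of Theorem 6.2.* Write the two primes as $O(1)$ symbols from $[q']$. Extend the header with one group of $t'$ slots per symbol, decoded by $\psi_m$. The ordinary header bits record which $m$ to use. We must keep these groups correct when their keys are deleted.

Each epoch starts with an extra stage, during which all blocks and the current index use the old prime. The stage draws the new prime and keeps it in the workspace. For each symbol of the new pair of primes, it performs $\lceil\sqrt m\rceil$ trials. A trial reads $t'$ distinct random slots. It *accepts* their keys if they decode to the symbol and none belongs to a tuple already accepted in this stage.

Accepted tuples go into one doubly linked list per group, with their keys represented by fingerprints under both primes. An index maps each member's fingerprint under the older prime to its tuple. This lets us test disjointness, and unlink a tuple when one of its keys is deleted, in $O(1)$ probes. The new lists and the previous epoch's lists occupy two more workspace files.

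When the stage ends, the new lists take over. From then until their successors take over, each group holds the first tuple of its list. Whenever that tuple changes, we locate its keys by their fingerprints and exchange them into the group. The tuples are disjoint, so the groups do not compete for keys.

These exchanges cause $O(1)$ extra replacements per update. Shortening epochs by a constant factor preserves Claim 5.2. We report failure if a list in use is empty, a key is not found, or the groups decode incorrectly at the end of an update. Thus the primes are always correct between operations. A rebuild keeps its prime in registers and ends by running the extra stage, with both primes equal to that one.

It remains to bound the probability of an empty list. Fix an update and a stage begun in its window, and suppose the stage's primes cause no collision on $X$. At least $3n/4-1$ keys are present throughout the window, and only $O(\sqrt m)$ keys belong to accepted tuples. Each trial therefore has constant probability of drawing only unused keys that stay present throughout the window.

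By Claim 6.3, conditioned on the past, each trial accepts such a tuple with probability $\Omega(1/q')$. The probability that some list receives none is $e^{-\Omega(m^{1/4})}$.

In expectation, $O(n)$ stages begin and $O(n)$ primes are drawn in the window. Summing over them, and adding the failures bounded in Section 5, gives $O(n^{-a})$. ∎

## References

[Bak78] H. G. Baker. List processing in real time on a serial computer. *Communications of the ACM*, 21(4), 1978.

[BBPV09] D. Belazzougui, P. Boldi, R. Pagh, and S. Vigna. Monotone minimal perfect hashing: Searching a sorted table with $O(1)$ accesses. *SODA*, 2009.

[BKT04] J. Bourgain, N. Katz, and T. Tao. A sum-product estimate in finite fields, and applications. *Geometric and Functional Analysis*, 14, 2004.

[BKZ24] M. A. Bender, W. Kuszmaul, and R. Zhou. Tight bounds for classical open addressing. *FOCS*, 2024.

[BKZ25] M. A. Bender, W. Kuszmaul, and R. Zhou. Optimal non-oblivious open addressing. *STOC*, 2025. arXiv:2503.13628.

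[DHKP97] M. Dietzfelbinger, T. Hagerup, J. Katajainen, and M. Penttonen. A reliable randomized algorithm for the closest-pair problem. *Journal of Algorithms*, 25(1), 1997.

[FG06] G. Franceschini and R. Grossi. Optimal implicit dictionaries over unbounded universes. *Theory of Computing Systems*, 39(2), 2006.

[FKK26] M. Farach-Colton, A. Krapivin, and W. Kuszmaul. Incremental open addressing has no time-space tradeoff. arXiv:2611.04186, 2026.

[FKS84] M. L. Fredman, J. Komlós, and E. Szemerédi. Storing a sparse table with $O(1)$ worst case access time. *Journal of the ACM*, 31(3), 1984.

[FN93] A. Fiat and M. Naor. Implicit $O(1)$ probe search. *SIAM Journal on Computing*, 22(1), 1993.

[GK07] A. Glibichuk and S. Konyagin. Additive properties of product sets in fields of prime order. In *Additive Combinatorics*, AMS, 2007.

[He26] S. He. Should tables be sorted? Revisited with a large language model. arXiv:2609.14032, 2026.

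[Kus22] W. Kuszmaul. A hash table without hash functions, and how to get the most out of your random bits. *FOCS*, 2022. arXiv:2209.06038.

[McD89] C. McDiarmid. On the method of bounded differences. In *Surveys in Combinatorics*, 1989.

[Mun86] J. I. Munro. An implicit data structure supporting insertion, deletion, and search in $O(\log^2n)$ time. *Journal of Computer and System Sciences*, 33(1), 1986.

[PT14] M. Pătraşcu and M. Thorup. Dynamic integer sets with optimal rank, select, and predecessor search. *FOCS*, 2014.

[Yao81] A. C.-C. Yao. Should tables be sorted? *Journal of the ACM*, 28(3), 1981.

[YZ26] S. Yingchareonthawornchai and G. Zuzic. Constant-time dynamic dictionaries need randomness. arXiv:2612.15100, 2026.
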